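\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\tri}{\{-1,0,1\}}
\newcommand{\bt}{\mathbf{t}}

\title{Permutation Branching Programs Below the\\ $\log n\cdot\log(1/\eps)$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit PRG with error $\eps$ for length-$n$ permutation read-once branching programs of width $w\le(\log n)^{c}$, where $c>0$ is an absolute constant. For $\log(1/\eps)\le 2^{\sqrt{\log n}}$, its seed length is
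\[
O\left(\left(w+\frac{\log(1/\eps)}{\log\log n}\right)\cdot\log n\right),
\]
and the program may read its input in any order. At error $1/\poly(n)$ this is $O(\log^2 n/\log\log n)$. The bound $O(\log(w/\eps)\cdot\log n)$ of Cohen, Doron, and Goldgraber (2026), like all those before it, is of order $\log^2 n$ at this error, even for constant width and a known order. For constant width and error $1/\poly(\log n)$, we reach the optimal seed length $O(\log n)$.

The generator applies $O(\log n/\log\log n)$ pseudorandom restrictions, all drawn from one shared random table. Reusing the table is sound because, under a random restriction, a permutation program decomposes into tests with short descriptions, and one table fools all such tests. The decomposition comes from a spectral bound, proved using forward and backward weights, on a matrix that records how strongly pairs of layers interact.

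The resulting seed length lies below the lower bound of Hoza, Pyne, and Vadhan for spectral analyses of the INW generator.
\end{abstract}

\tableofcontents

\section{Introduction}

A randomized algorithm with little memory acts on its coins as a \emph{read-once branching program} (BP). A central problem in pseudorandomness is to construct explicit \emph{pseudorandom generators} (PRGs) for such programs. For length $n$, width $w$ and error $\eps$, a random function with seed length $O(\log(nw/\eps))$ is a PRG. The explicit generators of Nisan \cite{Nis92} and of Impagliazzo, Nisan, and Wigderson (INW) \cite{INW94} use $O(\log(nw/\eps)\cdot\log n)$ bits.

More is known for \emph{permutation} BPs, in which every input bit permutes the states. Kouck\'y, Nimbhorkar, and Pudl\'ak \cite{KNP11}, De \cite{De11}, and Steinke \cite{Ste12} showed that INW fools them with seed length $O_w(\log(1/\eps)\cdot\log n)$. Braverman, Rao, Raz, and Yehudayoff (BRRY) \cite{BRRY14} obtained $O(\log(w\log n/\eps)\cdot\log n)$, even for regular programs. Cohen, Doron, and Goldgraber (CDG) \cite{CDG26} recently combined the advantages of these results for permutation BPs, proving the bound
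\begin{equation}\label{eq:cdg}
O\big((\log w+\log(1/\eps))\cdot\log n\big).
\end{equation}

All these bounds contain the term $\log n\cdot\log(1/\eps)$. In particular, at error $1/n$ none of them improves on Nisan's $O(\log^2 n)$. There are two known obstacles. First, the term is unavoidable in any analysis of INW that uses only spectral expansion, even at constant width \cite{HPV24}. Second, for permutation BPs of unbounded width with one accepting state, every PRG with error $1/\poly(n)$ needs $\Omega(\log^2n)$ bits \cite{HPV21}. Doron and Hoza \cite{DH25} point to the absence of a PRG with seed length $o(\log^2 n)$ for constant-width permutation BPs at error $1/n$. Lee and Viola \cite{LV25} ask for any improvement even for products over the group $S_3$.

\subsection{Our Result}

We reduce this term by a factor of $\log\log n$.

\begin{theorem}[Main result; informal]\label{thm:informal}
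Let $w\le(\log n)^{1/200}$ and $\log(1/\eps)\le 2^{\sqrt{\log n}}$. Permutation BPs of length $n$ and width $w$, reading their input in any order, are $\eps$-fooled by an explicit PRG with seed length
\[
O\left(\left(w+\frac{\log(1/\eps)}{\log\log n}\right)\cdot\log n\right).
\]
For products over a group of order $w$, the first summand $w$ can be replaced by $\log w$.
\end{theorem}

Theorem~\ref{thm:main} is the formal version. We have not optimized the exponent $1/200$. Within the stated range, the theorem compares with \eqref{eq:cdg} as follows.
\begin{itemize}
\item It is asymptotically better whenever $w=o(\log(1/\eps))$. For $\eps=1/\poly(n)$ it gives $O(\log^2n/\log\log n)$ at every width up to $(\log n)^{1/200}$.
\item For group products it is never worse, whatever the error.
\item For constant width and $\eps=1/\poly(\log n)$ it gives $O(\log n)$. This is optimal, since parities already require $\Omega(\log n)$ bits.
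\item It does not need to know the order in which the variables are read.
\end{itemize}
We do not reach the optimal $O(\log(nw/\eps))$ in general, and we do not improve \eqref{eq:cdg} for wide programs; see Section~\ref{sec:open}.

\subsection{Other Related Work}

Reingold, Steinke, and Vadhan \cite{RSV13} were the first to fool permutation BPs in any order with a polylogarithmic seed. Their Fourier growth bound was sharpened by Lee, Pyne, and Vadhan \cite{LPV22}. Together with the polarizing walks of Chattopadhyay, Hatami, Hosseini, and Lovett \cite{CHHL19}, it gives seed length $O_w(\log(n/\eps)\cdot\log(\log n/\eps))$. This is of order $\log n\log\log n$ at constant error. Forbes and Kelley \cite{FK18} fool general BPs of polynomial width in any order with $O(\log^3n)$ bits.

For some groups, much better error dependence is known. Gopalan, Kane, and Meka \cite{GKM18} obtained a nearly optimal seed for abelian groups, and Lee and Viola \cite{LV25} obtained an optimal one for fixed $p$-groups. The latter paper also achieves $O(\log n)$ at constant error, in any order, for fixed Dedekind groups. Theorem~\ref{thm:informal} extends that last bound to all finite groups.

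If the seeds may carry signed weights, seed length $\widetilde O(\log^{3/2}n)$ suffices at error $1/\poly(n)$, as shown by Pyne and Vadhan \cite{PV21}. Our generator is an ordinary, unweighted PRG. Cheng and Wu \cite{CW26} recently used the CDG analysis in derandomization algorithms that inspect the program.

\subsection{Proof Idea}

We use iterated pseudorandom restrictions \cite{AW89,GMRTV12,RSV13,FK18}. Each round assigns all but a fraction $p=(\log n)^{-\Theta(1)}$ of the remaining variables, so $O(\log n/\log\log n)$ rounds suffice. The goal is to spend only about $\log(1/\eps)$ fresh bits per round. The usual Fourier analysis would spend about $\log(1/\eps)/p$.

We draw the restrictions from a random table with $\poly(1/\eps)$ rows, and use the same table in every round. Sharing the expensive part of a sampler's seed is an old idea \cite{NZ96,Arm98,SZ99}. The difficulty here is that the program left after some rounds depends on the table. We therefore make the table good for all relevant tests at once, by a union bound. This is affordable only if each test can be described by fewer bits than the whole seed.

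A restricted program has no such description. Our main step writes it, up to a controlled remainder, as a linear combination of \emph{local products}, with coefficients of small total size. A local product has few factors, and each factor is a matrix product that reads only $\poly(w/p)$ variables.

To find this combination, let $K(t,t')$ measure how much a perturbation at layer $t$ is felt at layer $t'$. From a given layer we keep only the few later layers for which $K$ is large, and average out the others. The error is a sum over the first layer that was averaged out, and from that layer we repeat. Stopping at such a first layer is in the spirit of Forbes and Kelley \cite{FK18}. After $r$ repetitions, the remainder is controlled by the $(r-1)$-st power of the matrix of \emph{small} entries of $K$.

That matrix need not have small row sums. However, the total mass of $K$ across any cut is at most a backward weight times a forward weight. These weights are variants of those of BRRY and CDG, and they are bounded independently of $n$. Small entries and light cuts together force a small spectral norm, so the remainder decays geometrically.

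Passing from the spectral norm to a sum over layers loses the square root of the length. To remove this loss, we first show that only a bounded number of layers matter, independently of $n$. This last estimate is a version of Chazelle's $s$-energy bounds \cite{Cha11}. Its proof cuts the program recursively, as in Simon's factorization forests \cite{Sim90}.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains the definitions and the generator. Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:open} describes what remains open. Two standard arguments are deferred to Appendix~\ref{sec:missing}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. We write $\norm{\cdot}$ for the Euclidean norm of a vector and the operator norm of a matrix. A \emph{contraction} is a real matrix of norm at most $1$. Intervals such as $(a,b)$ and $(a,b]$ consist of integers. Matrix products are taken in increasing order of the index, and an empty product is the identity $\mathrm{Id}$.

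\subsection{Branching Programs}

\begin{definition}
A \emph{permutation BP} of length $n$ and width $w$ is a function $f:\{\pm1\}^n\to\{0,1\}$ of the form
\[
f(x)=e^\top P_1(x_{\sigma(1)})\cdots P_n(x_{\sigma(n)})\,\mathbf 1_A .
\]
Here the $P_t(\pm1)$ are $w\times w$ permutation matrices, $e$ is a standard basis vector, $A\subseteq[w]$, and $\sigma$ is an arbitrary permutation of $[n]$. The program has \emph{height at most $\chi$} if either $w\le\chi$, or all the $P_t(\pm1)$ lie in a group of order at most $2^\chi$.
\end{definition}

Every program has height at most $w$. A product over a group of order $w$, computed through the regular representation, has height at most $\lceil\log w\rceil$.

A map $\mathsf{Gen}:\{0,1\}^s\to\{\pm1\}^n$ \emph{$\eps$-fools} $f$ if the mean of $f\circ\mathsf{Gen}$ is within $\eps$ of the mean of $f$. It is \emph{explicit} if it is computable in time $\poly(n)$ and space $O(s)$.

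By renaming the states layer by layer, we may assume $P_t(1)=\mathrm{Id}$. This does not take the matrices out of any group that contained them all. Write $\pi_t=P_t(-1)$, and for $a\in\tri$ put
\begin{equation}\label{eq:layer}
P_t(a)=\frac{\mathrm{Id}+\pi_t}{2}+aB_t,\qquad B_t=\frac{\mathrm{Id}-\pi_t}{2}.
\end{equation}
This extends $f$ to $z\in\tri^n$. The value $f(z)$ is the acceptance probability when the zeros of $z$ are replaced by uniform bits. In particular, $f(0)$ is the mean of $f$. Fixing some variables of $f$ yields a permutation BP with the same length, width and bound on the height.

We need the following form of the BRRY weight bound.

\begin{lemma}[{\cite[Lemma 5]{BRRY14}, \cite[Lemma 3.2]{CDG26}}]\label{lem:brry}
Let $P_t,P'_t$, for $t=1,2,\ldots$, be $w\times w$ permutation matrices. Let $u_1\in\mathbb R^w$ and $u_{t+1}^\top=u_t^\top(P_t+P_t')/2$. Then
$\sum_t\norm{u_t^\top(P_t-P'_t)}_1\le 2w\norm{u_1}_1$.
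\end{lemma}

\subsection{Limited Independence}

A random string of bits is \emph{$k$-wise $\eta$-biased} if every nonempty parity of at most $k$ of its bits, viewed as a sign, has mean at most $\eta$ in absolute value.

\begin{theorem}[\cite{NN93,AGHP92}]\label{thm:bias}
A $k$-wise $\eta$-biased string of length $L$ can be sampled from $s=O(\log(k/\eta)+\log\log L)$ bits, in time $\poly(L,s)$ and space $O(s+\log L)$.
\end{theorem}

Consider $j$ linearly independent parities that together involve at most $k$ bits of such a string. Fourier expansion gives two facts.
\begin{itemize}
\item[(B1)] They take any prescribed values with probability at most $2^{-j}+\eta$.
\item[(B2)] Any $[-1,1]$-valued function of them has mean within $2^{j/2}\eta$ of its mean on a uniform string.
\end{itemize}

We also use a standard tail bound (see \cite{BR94}), proved in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:tail}
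Let $q\ge2$ be even. The average of $N$ random variables in $[-1,1]$ that are $q$-wise independent differs from its mean by more than $\delta$ with probability at most $(4q/(N\delta^2))^{q/2}$.
\end{lemma}

\subsection{The Generator}\label{sec:generator}

Fix $n,w,\chi,\eps$ such that
\begin{equation}\label{eq:range}
2\le w\le(\log n)^{1/200},\qquad 1\le\chi\le w,\qquad 1\le\log(1/\eps)\le2^{\sqrt{\log n}} .
\end{equation}
Let $C_0$ be a sufficiently large absolute constant. The main parameters are
\begin{gather*}
\ell=1+\Big\lceil\frac{\log\log n}{200}\Big\rceil,\qquad p=2^{-\ell},\qquad R=\Big\lceil\frac{4\log n}{\ell}\Big\rceil,\qquad \Lambda=\big\lceil C_0(\chi\ell+\log(1/\eps))\big\rceil,\\
W=4w^3/p,\qquad D=12^4W^9+1,\qquad d=w^2 .
\end{gather*}
There will be $R$ rounds, each using $O(\Lambda)$ fresh bits. The table is described by the auxiliary parameters
\begin{gather*}
J=\Lambda D,\qquad \delta=2^{-4\Lambda},\qquad \mu=\lceil3\log J\rceil+\ell+1,\qquad m=2^\mu,\\
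k=\lceil12\Lambda/\mu\rceil,\qquad\eta=\delta m^{-k},\qquad q=2\big\lceil C_0D(d^2\ell+\mu)\big\rceil ,
\end{gather*}
and by $N$, the least power of two that is at least $4q/\delta^4$. Since $w\le2^\ell$, the quantities $\log W$, $\log D$ and $\log R$ are $O(\ell)$. The quantities $\mu$, $\log(1/\eta)$ and $\log N$ are $O(\Lambda)$.

Let $\Sigma=\{0,1\}^{\ell+1}$. Define $\dec:\Sigma\to\tri$ to be $0$ if the first $\ell$ bits vanish, and otherwise the sign given by the last bit. Throughout, $Z\in\tri^n$ denotes the decoding of $n$ independent uniform symbols. Thus $\Pr[Z_t=0]=p$ and $\EE Z_t=0$.

\paragraph{The table.}
Let $\Gamma:\{0,1\}^b\to\Sigma^m$ sample a $J(\ell+1)$-wise $\delta2^{-J(\ell+1)}$-biased string. By Theorem~\ref{thm:bias} we can take $b=O(J\ell)$. Padding the seed, we may assume that $2^b\ge N$ and that $b$ has the form $2\cdot3^i$, so that the field $\mathbb F_{2^b}$ is explicit. The shared seed is a uniformly random polynomial $X$ of degree less than $q$ over $\mathbb F_{2^b}$. The rows of the table are the strings $\Gamma(X(y))$, where $y$ ranges over a fixed set of $N$ field elements.

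\paragraph{One round.}
Choose independently a uniform row index $y$, a hash $h\in(\{0,1\}^\mu)^n$, and a mask $\alpha\in\Sigma^n$. Both $h$ and $\alpha$ are $J\mu$-wise $\eta$-biased as strings of bits. Identifying $\{0,1\}^\mu$ with $[m]$, the round produces $Y\in\tri^n$ given by
\[
Y_t=\dec\big(\alpha_t\oplus\Gamma(X(y))_{h_t}\big).
\]

\paragraph{The output.}
Run $R$ independent rounds with the same $X$, obtaining $Y^{(1)},\ldots,Y^{(R)}$. Also draw an independent $\Lambda$-wise $2^{-2\Lambda}$-biased string $\beta\in\{\pm1\}^n$. The $t$-th output bit is the first nonzero element of $Y^{(1)}_t,\ldots,Y^{(R)}_t,\beta_t$.

\section{Proof of Main Result}\label{sec:main}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:range}. The generator of Section~\ref{sec:generator} is explicit, has seed length
\[
O\left(\left(\chi+\frac{\log(1/\eps)}{\log\log n}\right)\cdot\log n\right),
\]
and $\eps$-fools every permutation BP of length $n$, width $w$ and height at most $\chi$, in any order.
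\end{theorem}

Section~\ref{sec:local} shows that almost every table fools all local products. Section~\ref{sec:weights} sets up the weights. Section~\ref{sec:decomp} contains the decomposition, which handles matrix products with few nonconstant layers. Section~\ref{sec:length} bounds the number of layers that matter, and Section~\ref{sec:error} completes the proof.

\subsection{Local Products}\label{sec:local}

\begin{definition}
A \emph{local matrix} is a function on $\tri^n$ of the form
\[
z\mapsto U_1(z_{i_1})\cdots U_D(z_{i_D}),
\]
where $i_1,\ldots,i_D\in[n]$ are arbitrary and every $U_j(a)$ is a $d\times d$ contraction. A \emph{local function} is an entry of a local matrix, or its norm. A \emph{local product} is a product of at most $\Lambda$ local functions.

The shared seed $X$ is \emph{good} if, for this fixed $X$, every local product $\Phi$ satisfies
\[
|\EE\,\Phi(Y)-\EE\,\Phi(Z)|\le2^{-\Lambda}.
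\]
\end{definition}

Smaller matrices are padded with zeros, and constant contractions can be absorbed into neighboring factors. So any product of contractions of dimension at most $d$ is a local matrix, provided at most $D$ of its factors are nonconstant and each of those reads one coordinate. Note that the class of local products is invariant under permuting the coordinates.

Local products have real parameters. The next lemma, proved by chaining in Appendix~\ref{sec:missing}, reduces them to a finite family.

\begin{lemma}\label{lem:net}
There is a family $\mathcal F$ of functions $\tri^J\to[-1,1]$, with $\log|\mathcal F|=O(\Lambda Dd^2\ell)$, that has the following property. Every local product is uniformly within $\delta$ of a linear combination of functions $\Psi(z_{i_1},\ldots,z_{i_J})$ with $\Psi\in\mathcal F$, whose coefficients have total absolute value at most $3^\Lambda$.
\end{lemma}

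\begin{proposition}\label{prop:good}
The shared seed $X$ is good with probability at least $1-2^{-\Lambda}$.
\end{proposition}

\begin{proof}
Consider all functions of $g\in\Sigma^m$ of the form
\[
\varphi(g)=\Psi\big(\dec(a_1\oplus g_{c_1}),\ldots,\dec(a_J\oplus g_{c_J})\big),\qquad\Psi\in\mathcal F,\quad a_j\in\Sigma,\quad c_j\in[m].
\]
There are at most $|\mathcal F|2^{2J\mu}=2^{O(\Lambda D(d^2\ell+\mu))}$ of them. This is at most $\delta^{1-q}$ when $C_0$ is large enough.

The values $X(y)$ are uniform and $q$-wise independent. By Lemma~\ref{lem:tail} and the choice of $N$, the average of a given $\varphi$ over the table is within $\delta$ of the mean of $\varphi\circ\Gamma$, except with probability $\delta^q$. By (B2), that mean is within $\delta$ of the mean of $\varphi$ on a uniform $g$. Hence, with probability at least $1-\delta$, the table averages every $\varphi$ to within $2\delta$. We show that such an $X$ is good.

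Fix $\Psi\in\mathcal F$ and indices $i_1,\ldots,i_J$, and let $S$ be the set of these indices. For each fixed $h$ and $\alpha$, the value $\Psi(Y_{i_1},\ldots,Y_{i_J})$ is one of the functions $\varphi$ applied to the chosen row. So, at a cost of $2\delta$, we may replace the row by a uniform $g\in\Sigma^m$.

Partition $S$ according to the value of $h$, and choose a spanning tree of each part. Call $h$ \emph{bad} if the resulting forest has at least $k$ edges. There are at most $J^{2k}$ forests on $S$ with $k$ edges. For each of them, equality of $h$ along all edges amounts to $k\mu$ independent linear equations. By (B1) and $m\ge J^3$,
\[
\Pr[h\text{ is bad}]\le J^{2k}(m^{-k}+\eta)\le2m^{-k/3}\le2\delta .
\]

Fix an $h$ that is not bad. After averaging over $g$, the test depends on $\alpha$ only through the sums $\alpha_i\oplus\alpha_{i'}$ over the edges of the forest. These are fewer than $k(\ell+1)\le k\mu$ independent parities. By (B2), replacing $\alpha$ by a uniform string costs at most $m^k\eta=\delta$. With $\alpha$ uniform, the decoded string is distributed as $Z$.

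The total error for $\Psi$ is at most $2\delta+4\delta+\delta=7\delta$. By Lemma~\ref{lem:net}, the error for any local product is at most $7\cdot3^\Lambda\delta+2\delta\le2^{-\Lambda}$.
\end{proof}

\subsection{Weights Under a Random Restriction}\label{sec:weights}

We will apply the decomposition both to programs and to their tensor squares, so we work in a setting that includes both.

\begin{definition}
A \emph{system} consists of square contractions $M_t(a)$ and orthogonal projections $Q_t$, for $t\in[n]$ and $a\in\tri$, all of one dimension, which is at most $d$. Writing $\overline M_t=\EE M_t(Z_t)$ and $\Delta_t(a)=M_t(a)-\overline M_t$, we require that
\[
\Delta_t(a)=Q_t\Delta_t(a)Q_t .
\]
For an interval $I$, put $F_I(z)=\prod_{t\in I}M_t(z_t)$, and put $F=F_{(0,n]}$. The \emph{size} of the system is the number of $t$ with $Q_t\ne0$. It has \emph{weight at most $W'$} if, for every $0\le\tau\le n$,
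\begin{equation}\label{eq:weight}
\sum_{t>\tau}\EE\norm{F_{(\tau,t)}(Z)\,Q_t}\le W'
\qquad\text{and}\qquad
\sum_{1\le t\le\tau}\EE\norm{Q_t\,F_{(t,\tau]}(Z)}\le W'.
\end{equation}
\end{definition}

The two sums are the forward and backward weights at the cut $\tau$. For $S\subseteq[n]$, let $F_I^S$ be obtained from $F_I$ by replacing $M_t(z_t)$ with $\overline M_t$ for every $t\notin S$. Let $\overline F_I=F_I^\emptyset$. Since $F_I^S(Z)=\EE[F_I(Z)\mid Z_S]$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\EE\,\psi(F_I^S(Z))\le\EE\,\psi(F_I(Z))\qquad\text{for every convex }\psi .
\end{equation}
Replacing the factors one at a time, from left to right, gives the identity
\begin{equation}\label{eq:exit}
F_{(a,n]}=F^S_{(a,n]}+\sum_{t>a,\ t\notin S}F^S_{(a,t)}\,\Delta_t\,F_{(t,n]} .
\end{equation}

A permutation BP that reads its input in the standard order defines a system. Take $M_t=P_t$ from \eqref{eq:layer}, and let $Q_t$ be the projection onto the orthogonal complement of the vectors fixed by $\pi_t$. In this case $\Delta_t(a)=aB_t$.

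\begin{lemma}\label{lem:weight}
The system of a width-$w$ permutation BP has weight at most $W/2$. Moreover, for every $V\subseteq[n]$ and $0\le a\le n$, each of $F^V_{(0,a]}$ and $F^V_{(0,a]}\otimes F^V_{(0,a]}$ is the full product of a system of size at most $|V|$ and weight at most $W$.
\end{lemma}

\begin{proof}
Fix $\tau$ and $i\in[w]$, and let $u_t^\top$ be the $i$-th row of $F_{(\tau,t)}(Z)$. For fixed $Z$, apply Lemma~\ref{lem:brry}. Use the pair $(\mathrm{Id},\pi_t)$ when $Z_t=0$, and two copies of $P_t(Z_t)$ otherwise. This gives
\[
\sum_{t>\tau:\,Z_t=0}\norm{u_t^\top(\mathrm{Id}-\pi_t)}_1\le2w .
\]
As $Z_t$ is independent of $u_t$, we get $\sum_{t>\tau}\EE\norm{u_t^\top(\mathrm{Id}-\pi_t)}_1\le2w/p$.

For any vector $u$, each entry of $u^\top Q_t$ is the difference between an entry of $u$ and the average of $u$ on its $\pi_t$-cycle. This difference is at most $\norm{u^\top(\mathrm{Id}-\pi_t)}_1$ in absolute value. Hence $\norm{u^\top Q_t}\le\sqrt w\norm{u^\top(\mathrm{Id}-\pi_t)}_1$. Summing over the $w$ rows bounds the forward weight by $2w^{5/2}/p\le W/2$. The backward weight is bounded by the same argument, applied to the transposed matrices in reverse order.

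To obtain $F^V_{(0,a]}$, replace $M_t$ by $\overline M_t$ for $t\le a$ outside $V$, and by $\mathrm{Id}$ for $t>a$. Set $Q_t=0$ at all these layers. By \eqref{eq:jensen}, the weight is still at most $W/2$.

For the tensor square of this system, let $\Pi_t=\mathrm{Id}-Q_t$, and use the projections
\[
Q'_t=\mathrm{Id}-\Pi_t\otimes\Pi_t=Q_t\otimes\mathrm{Id}+\Pi_t\otimes Q_t .
\]
Neither $\Pi_tM_t(\cdot)$ nor $M_t(\cdot)\Pi_t$ depends on its argument, so this defines a system. It has the same size. For any contraction $G$ we have $\norm{(G\otimes G)Q'_t}\le2\norm{GQ_t}$, and similarly on the left. So the weight at most doubles.
\end{proof}

\subsection{The Decomposition}\label{sec:decomp}

We start with the spectral estimate.

\begin{lemma}\label{lem:spectral}
Let $K$ be a nonnegative, strictly upper triangular matrix with entries at most $\gamma$. Suppose its row and column sums are at most $W$, and that $\sum_{t\le\tau<t'}K(t,t')\le W^2$ for every $\tau$. Then $\norm K\le5W\gamma^{1/4}$.
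\end{lemma}

\begin{proof}
View $K$ as the edge weights of an undirected graph, and take any nonempty set $S$ of vertices. Split $S$ into consecutive groups of $j=\lceil W/\sqrt\gamma\rceil$ elements, the last group possibly smaller. The edges inside groups weigh at most $|S|(j-1)\gamma/2\le|S|W\sqrt\gamma/2$ in total. Every other edge in $S$ crosses one of at most $|S|/j$ cuts, so those edges weigh at most $|S|W^2/j\le|S|W\sqrt\gamma$. Hence some vertex has weighted degree at most $3W\sqrt\gamma$ inside $S$.

Starting from the whole graph, repeatedly delete such a vertex, and direct each edge away from the endpoint that is deleted first. The resulting nonnegative matrix $H$ satisfies $H+H^\top=K+K^\top$. Its row sums are at most $3W\sqrt\gamma$, and its column sums are at most $2W$. The squared norm of a nonnegative matrix is at most its largest row sum times its largest column sum, so $\norm H\le\sqrt6\,W\gamma^{1/4}$. Finally, $0\le K\le H+H^\top$ entrywise, which gives $\norm K\le2\norm H\le5W\gamma^{1/4}$.
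\end{proof}

\begin{proposition}\label{prop:short}
There is an absolute constant $C_1$ for which the following holds. Let $X$ be good, and consider a system of weight at most $W$ and size at most $n_0$, where $n_0\ge1$. If $0<\xi<1$ and $\Lambda\ge C_1\log(n_0W/\xi)$, then $\norm{\EE F(Y)-\overline F}\le\xi$.
\end{proposition}

\begin{proof}
\emph{Step 1: heavy and light pairs.}
For $1\le t<t'\le n$, define
\[
K(t,t')=\EE\norm{Q_t\,F_{(t,t')}(Z)\,Q_{t'}},
\]
and let all other entries of $K$ be zero. By \eqref{eq:weight}, the row and column sums of $K$ are at most $W$. If $t\le\tau<t'$, independence gives
\[
K(t,t')\le\EE\norm{Q_tF_{(t,\tau]}(Z)}\cdot\EE\norm{F_{(\tau,t')}(Z)Q_{t'}}.
\]
Summing over $t$ and $t'$ shows that the mass of $K$ across every cut is at most $W^2$.

Set $\gamma=12^{-4}W^{-8}$ and $S_t=\{t':K(t,t')>\gamma\}$. Then $|S_t|\le W/\gamma=D-1$. Let $K_\gamma$ be $K$ with its entries larger than $\gamma$ replaced by zero. By Lemma~\ref{lem:spectral},
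\begin{equation}\label{eq:light}
\norm{K_\gamma}\le\frac1{2W}.
\end{equation}
We also set $S_0=\emptyset$ and $Q_0=\mathrm{Id}$.

\emph{Step 2: the expansion.}
Write $G_{t,t'}=F^{S_t}_{(t,t')}$ and $G_t=F^{S_t}_{(t,n]}$. A \emph{chain} of length $|\bt|=j$ is a sequence $\bt$ of the form $0=t_0<t_1<\cdots<t_j\le n$, with $t_i\notin S_{t_{i-1}}$ for all $i\ge1$. Put
\[
H_\bt=\prod_{i=1}^jG_{t_{i-1},t_i}\,\Delta_{t_i}.
\]
Let $r=2+\lceil\log(4\sqrt{n_0}/\xi)/\log W\rceil$. We have $r\le\Lambda$ if $C_1$ is large enough. Applying \eqref{eq:exit} $r$ times, always with $S=S_a$, gives the pointwise identity
\begin{equation}\label{eq:expansion}
F=\overline F+\sum_{j=1}^{r-1}\ \sum_{|\bt|=j}H_\bt\,G_{t_j}+\sum_{|\bt|=r}H_\bt\,F_{(t_r,n]} .
\end{equation}

\emph{Step 3: the coefficients.}
For $t'>t$ with $t'\notin S_t$, let $a$ be the largest element of $S_t\cup\{t\}$ below $t'$. Then $G_{t,t'}=F^{S_t}_{(t,a]}\,\overline F_{(a,t')}$. Define
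\[
\kappa(t,t')=\norm{\overline F_{(a,t')}Q_{t'}}.
\]
For fixed $t$ there are at most $D$ possible values of $a$. By \eqref{eq:weight} and \eqref{eq:jensen}, each contributes at most $W$ to $\sum_{t'}\kappa(t,t')$. So the numbers $\kappa_\bt=\prod_i2\kappa(t_{i-1},t_i)$ satisfy
\begin{equation}\label{eq:mass}
\sum_{|\bt|=j}\kappa_\bt\le(2DW)^j .
\end{equation}
If $\kappa_\bt=0$ then $H_\bt=0$, and we discard the chain. Since $\Delta_{t'}=Q_{t'}\Delta_{t'}$ and $\norm{\Delta_{t'}}\le2$, each of
\[
\frac{G_{t,t'}\Delta_{t'}}{2\kappa(t,t')},\qquad\frac{Q_tG_{t,t'}Q_{t'}}{\kappa(t,t')},\qquad G_t
\]
is a local matrix.

\emph{Step 4: short chains.}
Let $|\bt|=j$ with $1\le j<r$. Under $Z$, the matrix $H_\bt G_{t_j}$ has mean zero, because $\Delta_{t_1}(Z_{t_1})$ has mean zero and is independent of the other factors. Each entry of this matrix is $\kappa_\bt$ times a sum of $d^j$ local products. As $X$ is good,
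\[
\norm{\EE\big[H_\bt(Y)G_{t_j}(Y)\big]}\le\kappa_\bt\,d^{j+1}2^{-\Lambda}.
\]

\emph{Step 5: the remainder.}
Let $|\bt|=r$. Since $\Delta_t=Q_t\Delta_tQ_t$ and $F_{(t_r,n]}$ is a contraction, we have pointwise
\[
\norm{H_\bt F_{(t_r,n]}}\le\rho_\bt:=2^r\prod_{i=1}^r\norm{Q_{t_{i-1}}G_{t_{i-1},t_i}Q_{t_i}}.
\]
The function $\rho_\bt$ is $\kappa_\bt$ times a local product. Hence $\EE\rho_\bt(Y)\le\EE\rho_\bt(Z)+\kappa_\bt2^{-\Lambda}$.

The factors of $\rho_\bt$ read disjoint sets of coordinates. Put $v(t)=\norm{\overline F_{(0,t)}Q_t}$, so that $\norm v\le\norm v_1\le W$. By \eqref{eq:jensen} and the definition of a chain,
\[
\EE\rho_\bt(Z)\le2^r\,v(t_1)\,K_\gamma(t_1,t_2)\cdots K_\gamma(t_{r-1},t_r).
\]
The vector $v^\top K_\gamma^{r-1}$ is supported on the at most $n_0$ indices $t$ with $Q_t\neq0$. Therefore Cauchy--Schwarz and \eqref{eq:light} give
\[
\sum_{|\bt|=r}\EE\rho_\bt(Z)\le2^r\norm{v^\top K_\gamma^{r-1}}_1\le2^r\sqrt{n_0}\,W(2W)^{1-r}=2\sqrt{n_0}\,W^{2-r}\le\frac\xi2 .
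\]

Combining Steps 4 and 5 with \eqref{eq:expansion} and \eqref{eq:mass}, we obtain
\[
\norm{\EE F(Y)-\overline F}\le\frac\xi2+r(2dDW)^r2^{-\Lambda}.
\]
Now $2dDW=W^{O(1)}$ and $r\log W=O(\log(n_0W/\xi))$. So the last term is at most $\xi/2$ when $C_1$ is large enough.
\end{proof}

\subsection{The Effective Length}\label{sec:length}

Proposition~\ref{prop:short} with $n_0=n$ already suffices for error $1/\poly(n)$. For larger errors we need a bound on $n_0$ that does not involve $n$.

In this subsection, fix the system of a permutation BP of width $w$ and height at most $\chi$. For an interval $I$, let $\mathcal G_I$ be the group generated by $\{\pi_t:t\in I\}$. Let $Q_I$ be the projection onto the vectors that sum to zero on every orbit of $\mathcal G_I$. For $t\in I$, the projection $Q_I$ commutes with $P_t(a)$, and $Q_IQ_t=Q_t$.

\begin{lemma}\label{lem:contract}
If $u=Q_Iu$, then $\EE\norm{u^\top F_I(Z)}^2\le(1-1/W)\norm u^2$.
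\end{lemma}

\begin{proof}
Assume $u\ne0$. Some entry of $u$ has absolute value at least $\norm u/\sqrt w$, and $u$ sums to zero on the orbit $\mathcal O$ containing it. So, among the sorted values of $u$ on $\mathcal O$, two consecutive ones differ by some $g\ge\norm u/w^{3/2}$. Let $S\subsetneq\mathcal O$ be the set of states above this gap.

Since $\mathcal O$ is an orbit, there is a first $t\in I$ for which $\pi_t$ does not preserve $S$. The earlier layers only permute and average entries within $S$ and within $\mathcal O\setminus S$. Thus, whatever $Z$ is, the vector $u_t$ entering layer $t$ still has a gap of at least $g$ between these two sets. It follows that $\norm{u_t^\top B_t}\ge g/2$.

By \eqref{eq:layer}, every vector $v$ and every layer $t'$ satisfy
\[
\norm{v^\top P_{t'}(a)}^2=\norm v^2-(1-a^2)\norm{v^\top B_{t'}}^2 .
\]
So no layer increases the squared norm, and layer $t$ decreases it in expectation by at least $pg^2/4\ge\norm u^2/W$.
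\end{proof}

\begin{lemma}\label{lem:energy}
Let $\omega_t=\EE\norm{e^\top F_{(0,t)}(Z)Q_t}^2$. Then $\sum_t\omega_t^{1/4}\le(8W)^\chi$.
\end{lemma}

\begin{proof}
Define $\lambda(I)=\min\{\operatorname{rank}Q_I,\lfloor\log|\mathcal G_I|\rfloor\}$, which is at most $\chi$. If $I'\subseteq I$ and $Q_{I'}\ne Q_I$, then the rank drops and $\mathcal G_{I'}$ is a proper subgroup of $\mathcal G_I$. Hence $\lambda(I')\le\lambda(I)-1$.

We prove the following by induction on $\lambda(I)$. For $I=(a,a']$ and any random vector $u$ independent of $Z_I$,
\begin{equation}\label{eq:energy}
\sum_{t\in I}\Big(\EE\norm{u^\top F_{(a,t)}(Z)Q_t}^2\Big)^{1/4}\le(8W)^{\lambda(I)}\big(\EE\norm u^2\big)^{1/4}.
\end{equation}
If $\lambda(I)=0$, the left side vanishes. Otherwise, replace $u$ by $Q_Iu$, which does not change the left side or increase the right side.

Cut $I$ from left to right into blocks $I_0,I_1,\ldots$. Each block ends as soon as $Q_{I_j}=Q_I$; the last block may end before this happens. The vector entering $I_j$ lies in the range of $Q_I$ and is independent of $Z_{I_j}$. By Lemma~\ref{lem:contract}, its second moment is at most $(1-1/W)^j\,\EE\norm u^2$.

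The induction hypothesis applies to $I_j$ with its last layer removed. The term of that last layer is at most the fourth root of the second moment entering $I_j$. So $I_j$ contributes at most
\[
\big((8W)^{\lambda(I)-1}+1\big)(1-1/W)^{j/4}\big(\EE\norm u^2\big)^{1/4}.
\]
Since $\sum_{j\ge0}(1-1/W)^{j/4}\le4W$, this proves \eqref{eq:energy}. Take $I=(0,n]$ and $u=e$.
\end{proof}

\subsection{Error Analysis}\label{sec:error}

\begin{proposition}\label{prop:round}
Let $X$ be good, and put $\eps_0=\eps/(4R)$. Every permutation BP $f$ of length $n$, width $w$ and height at most $\chi$ satisfies $|\EE f(Y)-f(0)|\le\eps_0$.
\end{proposition}

\begin{proof}
The only property of $Y$ that we use is that it fools local products. This property is invariant under permuting coordinates, so we may assume that $f$ reads its input in the standard order. Set
\[
\theta=\frac{\eps_0}{3w(8W)^\chi},\qquad n_0=\frac{(8W)^\chi}\theta,\qquad\xi=\Big(\frac{\eps_0}{6wWn_0}\Big)^2,\qquad V=\{t:\omega_t^{1/4}>\theta\}.
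\]
By Lemma~\ref{lem:energy},
\[
|V|\le n_0\qquad\text{and}\qquad\sum_{t\notin V}\sqrt{\omega_t}\le\theta(8W)^\chi=\frac{\eps_0}{3w}.
\]
We have $\log(n_0W/\xi)=O(\chi\ell+\log(1/\eps))$, with a constant that does not depend on $C_0$. So, for $C_0$ large enough, Proposition~\ref{prop:short} applies with error $\xi$ to all the systems built from $V$ in Lemma~\ref{lem:weight}. In particular,
\begin{equation}\label{eq:mainpart}
\big|\EE\,e^\top F^V(Y)\mathbf 1_A-f(0)\big|\le\sqrt w\,\xi\le\eps_0/3 .
\end{equation}

By \eqref{eq:exit} and $\norm{\Delta_t}\le1$, for every $z$ we have
\begin{equation}\label{eq:outside}
\big|f(z)-e^\top F^V(z)\mathbf 1_A\big|\le\sqrt w\sum_{t\notin V}\norm{e^\top F^V_{(0,t)}(z)Q_t}.
\end{equation}
For $t\notin V$, let $a$ be the largest element of $V\cup\{0\}$ below $t$. Put $G=F^V_{(0,a]}$ and $L_t=\overline F_{(a,t)}Q_t$. By \eqref{eq:weight} and \eqref{eq:jensen}, applied at each possible $a$,
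\[
\sum_{t\notin V}\norm{L_t}\le(|V|+1)W\le2n_0W .
\]

The square of the $t$-th summand in \eqref{eq:outside} is
\[
\norm{e^\top GL_t}^2=(e\otimes e)^\top(G\otimes G)\operatorname{vec}(L_tL_t^\top),
\]
where $\operatorname{vec}$ lists the entries of a matrix as a vector. We have $\norm{\operatorname{vec}(L_tL_t^\top)}\le\sqrt w\norm{L_t}^2$. Under $Z$, this square has mean at most $\omega_t$, by \eqref{eq:jensen}. Applying Proposition~\ref{prop:short} to $G\otimes G$, its mean under $Y$ is at most $\omega_t+\xi\sqrt w\norm{L_t}^2$. Therefore the right side of \eqref{eq:outside} has mean under $Y$ at most
\[
\sqrt w\sum_{t\notin V}\Big(\sqrt{\omega_t}+w^{1/4}\sqrt\xi\norm{L_t}\Big)\le\frac{\eps_0}3+w^{3/4}\sqrt\xi\cdot2n_0W\le\frac{2\eps_0}3 .
\]
Adding \eqref{eq:mainpart} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Error.}
Fix a program $f$ and a good $X$. Let $f_j$ be $f$ with the variables assigned in the first $j$ rounds fixed. Then $f_j(0)=f_{j-1}(Y^{(j)})$, and $Y^{(j)}$ is independent of $f_{j-1}$. Proposition~\ref{prop:round} holds for all programs simultaneously, so it applies to $f_{j-1}$ even though that program depends on $X$. Hence
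\[
|\EE f_R(0)-f(0)|\le R\eps_0=\eps/4 .
\]

Let $k_0=\lceil\log(4/\eps)/\log n\rceil$, and note that $2\le k_0\ell\le\Lambda$. The indicator that $k_0$ given coordinates are all zero is a local product. So, in one round, this event has probability at most $p^{k_0}+2^{-\Lambda}\le2p^{k_0}\le p^{k_0/2}$. The probability that at least $k_0$ variables remain unassigned after all rounds is therefore at most
\[
n^{k_0}p^{k_0R/2}\le n^{-k_0}\le\eps/4 .
\]
If fewer than $k_0$ variables remain, then (B2) gives $|\EE_\beta f_R(\beta)-f_R(0)|\le2^{-\Lambda}$. The value of $f$ on the output of the generator is $f_R(\beta)$. Including the probability that $X$ is not good (Proposition~\ref{prop:good}), the total error is at most $\eps/2+2\cdot2^{-\Lambda}\le\eps$.

\emph{Seed length.}
By Theorem~\ref{thm:bias}, each round and the string $\beta$ use $O(\Lambda+\log\log n)=O(\Lambda)$ bits. The polynomial $X$ uses
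\[
qb=O\big(\Lambda D^2\ell\,(d^2\ell+\mu)\big)
\]
bits. We have $W\le4\cdot2^{4\ell}$ and $d^2\le2^{4\ell}$, so $D^2d^2=O(2^{76\ell})=O((\log n)^{0.38})$. By \eqref{eq:range}, $\mu=O(\ell+\log\Lambda)=O(\sqrt{\log n})$. Thus $qb=O(\Lambda(\log n)^{0.9})=O(\Lambda R)$. The whole seed has length
\[
O(\Lambda R)=O\left(\chi\log n+\frac{\log(1/\eps)\cdot\log n}{\log\log n}\right).
\]

\emph{Explicitness.}
Each output bit is computed by $R$ evaluations of $X$ and $O(R)$ calls to the samplers of Theorem~\ref{thm:bias}. This takes time $\poly(n)$ and space linear in the seed length.
\end{proof}

\section{The Remaining Gap}\label{sec:open}

The ideal statement is an explicit PRG with seed length $O(\log(nw/\eps))$. Theorem~\ref{thm:main} attains it for constant width and error $1/\poly(\log n)$. Elsewhere it falls short in three ways.

First, the saving in the error term is only a factor of $\log\log n$. The shared seed in our construction grows polynomially in $1/p$, which prevents us from making $p$ smaller than $1/\poly(\log n)$. In particular, we do not obtain seed length $\log^{2-\Omega(1)}n$ at error $1/n$, which is the hypothesis studied in \cite{DH25}.

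Second, the shared seed also grows polynomially in $w$, and this is the source of the restriction on the width. Beyond that range we do not improve \eqref{eq:cdg}.

Third, the term $\chi\log n$ comes from Lemma~\ref{lem:energy}. For group products it is $O(\log w\cdot\log n)$, as in \eqref{eq:cdg}. We do not know whether the same can be achieved for all permutation BPs while keeping the improved dependence on $\eps$.

\appendix

\section{Missing Proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Let $T$ be the sum of the centered variables. Its $q$-th moment is the same as for fully independent variables with the same marginals. In the independent case, Hoeffding's inequality gives $\Pr[|T|>x]\le2\exp(-x^2/(2N))$. Integrating this bound yields
\[
\EE T^q\le2(2N)^{q/2}(q/2)!\le(4qN)^{q/2}.
\]
Now apply Markov's inequality at $(\delta N)^q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:net}]
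Regard a local function as a function $\phi:\tri^D\to[-1,1]$ of $D$ formal variables. By a volume argument, for $0<\zeta\le1$ the set of $d\times d$ contractions contains a $\zeta$-net, in operator norm, of size at most $(3/\zeta)^{d^2}$.

For $j\ge1$, round each of the $3D$ matrices defining $\phi$ to the net with $\zeta=2^{-j}/D$. This moves the local matrix by at most $2^{-j}$ in norm. So the rounded function $\phi^{(j)}$ is uniformly within $2^{-j}$ of $\phi$. The number of possibilities for $\phi^{(j)}$ is at most
\[
(d^2+1)(3D2^j)^{3Dd^2}\le2^{\nu j},\qquad\text{where }\nu=O(Dd^2\ell).
\]
Put $\phi^{(0)}=0$ and $\psi_j=(\phi^{(j)}-\phi^{(j-1)})/(3\cdot2^{-j})$. Then $|\psi_j|\le1$, there are at most $2^{2\nu j}$ possibilities for $\psi_j$, and
\[
\phi=\sum_{j\ge1}3\cdot2^{-j}\psi_j .
\]

Pad a local product with factors equal to $1$, so that it has exactly $\Lambda$ factors, and expand each factor in this way. The term indexed by $(j_1,\ldots,j_\Lambda)$ is a $[-1,1]$-valued function of $J=\Lambda D$ formal variables, with coefficient $3^\Lambda2^{-\sum_ij_i}$. These coefficients sum to $3^\Lambda$. The terms with $\sum_ij_i>14\Lambda$ have total coefficient at most
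\[
3^\Lambda\,2^{-7\Lambda}\Big(\sum_{j\ge1}2^{-j/2}\Big)^\Lambda\le8^\Lambda\,2^{-7\Lambda}=\delta ,
\]
and we drop them.

Let $\mathcal F$ consist of all functions that can occur in the remaining terms. There are at most $2^{14\Lambda}$ sequences of positive integers with sum at most $14\Lambda$. Each gives at most $2^{28\nu\Lambda}$ functions. Hence $\log|\mathcal F|=O(\Lambda Dd^2\ell)$.
\end{proof}

\end{document}
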